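\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts}
\usepackage[colorlinks=true]{hyperref}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title{Permutation Patterns Beyond the Four-Cycle Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All patterns of order 3 in a permutation of size $n$ can be counted in nearly linear time. For order 4, the problem is equivalent to counting 4-cycles in a sparse graph. In terms of the matrix multiplication exponent $\omega$, the best running time has the exponent $\frac{4\omega-1}{2\omega+1}$ of Yuster and Zwick (2004), which is $7/5$ even if $\omega=2$.

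We show that this exponent is not optimal, whatever the value of $\omega$. The main case is $\omega=2$, where we count 4-cycles and all 4-patterns deterministically in time $O(n^{7/5-\delta})$, for a constant $\delta>0$. The algorithm rests on a data structure that returns entries of a matrix product without computing the product, even when one factor is almost as large as the product.

We also show, with no assumption on $\omega$, that patterns of any fixed order $k$ can be counted in nearly linear time with error $o(n^{k-3/2})$. For $k=4$, this is below the sampling noise of every nonconstant combination of pattern counts in a random permutation.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A large permutation can be described by the small permutations that appear inside it. A pattern $\sigma\in S_k$ \emph{occurs} in $\pi\in S_n$ at positions $i_1<\dots<i_k$ if the values $\pi(i_1),\dots,\pi(i_k)$ have the same relative order as $\sigma$. For example, \emph{2413} occurs in $\underline{3}\,\underline{5}\,\underline{1}\,6\,2\,\underline{4}$. We write $\#\sigma(\pi)$ for the number of occurrences. The list of these numbers over all $\sigma\in S_k$ is the \emph{$k$-profile} of $\pi$. Many rank correlations and independence tests are linear functions of the profile, so the cost of computing it matters in statistics as well as in combinatorics.

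Berendsohn, Kozma and Marx count a $k$-pattern in time $n^{k/4+o(k)}$~\cite{BKM}. Their lower bound for large $k$ assumes the exponential-time hypothesis, whose status has recently changed, see~\cite{Koz}. For small $k$, Even-Zohar and Leng introduced corner trees, which give the 3-profile and 23 of the 24 dimensions of the 4-profile in nearly linear time~\cite{EL}. They obtained the last dimension in time $\tilde O(n^{3/2})$, and asked for the complexity of the full 4-profile. Their approach was extended to $k\le7$ in~\cite{BL}.

Dudek and Gawrychowski identified the 4-profile with a classical graph problem.

\begin{quote}
\emph{The 4-profile can be computed in time $\tilde O(n^{c})$ if and only if the 4-cycles of a simple graph with $m$ edges can be counted in time $\tilde O(m^{c})$}~\cite{DG20}.
\end{quote}

\noindent
The same equivalence holds for the quartet distance between two trees with $n$ leaves~\cite{DG19}. All three problems thus inherit the exponent
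$$ \frac{4\omega-1}{2\omega+1} $$
from the algorithm of Yuster and Zwick~\cite{YZ,VWWY}, where $\omega$ is the exponent of matrix multiplication. A general framework for combining join algorithms with matrix multiplication arrives at the same value~\cite{AHS}. If matrix multiplication is optimal, that is $\omega=2$, this exponent is $7/5$, while the known conditional lower bound is $4/3$. Closing the gap is described as a major open problem in~\cite{BE}.

\medskip
Our main result is that $7/5$ is not the answer.

\begin{theorem}\label{main}
If $\omega=2$, then there is $\delta>0$ such that the 4-cycles of a graph with $m$ edges can be counted deterministically in time $O(m^{7/5-\delta})$.
\end{theorem}

If $\omega>2$, then the exponent above can already be lowered by rectangular matrix multiplication, as in~\cite{YZ}. That saving vanishes at $\omega=2$. The two cases together give an unconditional statement.

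\begin{corollary}\label{all}
There is $c<\frac{4\omega-1}{2\omega+1}$ such that the 4-profile of a permutation of size $n$, the number of 4-cycles in a graph with $n$ edges, and the quartet distance between two trees with $n$ leaves can all be computed in time $O(n^c)$.
\end{corollary}

We do not close the gap. Our $\delta$ is extremely small, and the new algorithm helps only if $\omega$ is $2$ or very close to it. In particular, it does not lower the numerical exponent that follows from today's matrix multiplication bounds. What it shows is that the limit of the Yuster--Zwick method is not the limit of the problem.

In the hard case of their algorithm, one needs a few entries of a product of two sparse matrices. Three quantities there are all $m^{7/5}$: the cost of computing these entries one by one, the size of the product, and the size of the larger factor as a dense matrix. We shrink that factor slightly by hashing, at the price of having several products. Section~\ref{products} then builds a data structure for the entries of a product, whose saving is large enough to pay that price. Section~\ref{cycles} applies it to cycles.

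The closest earlier work is by Alman and Vassilevska Williams~\cite{AV}. They showed that a sparse set of entries of an $N\times D$ by $D\times N$ product can be computed in time polynomially below $N^2$ when $D$ is a small power of $N$, and used this for lopsided triangle problems. We take from them the idea of answering queries from a table smaller than the product, together with a few multiplications. Their construction uses a specific identity for very thin products. Here the inner dimension almost equals the number of rows, and our construction is different.

\medskip
A statistical test does not need every digit of a pattern count, only those above the sampling noise. Random sampling of $k$-tuples gives error of order $n^{k-1/2}$ in linear time. This is too coarse for the usual consistent independence tests, whose statistics fluctuate by about $n^{k-1}$ under independence~\cite{Jan,EL}. Multiplicative approximation is possible in nearly linear time for $k\le5$~\cite{BMS}, and is conditionally hard in general~\cite{Opl}. In Section~\ref{estimates} we show that a small additive error is attainable for every order.

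\begin{theorem}\label{approx}
Fix $k$. Given $\pi\in S_n$ and $\varepsilon>0$, one can compute for all $\sigma\in S_k$
\begin{itemize}
\item[(a)] $\#\sigma(\pi)$ up to an error of $\varepsilon n^k$, deterministically, in time $\tilde O(n+\varepsilon^{-1})$;
\item[(b)] an unbiased estimate of $\#\sigma(\pi)$ with standard deviation at most $\varepsilon n^k$, in time $\tilde O(n+\varepsilon^{-2/3})$. The time is $O(n)$ if $\varepsilon\ge n^{-3/2+c}$ for a fixed $c>0$.
\end{itemize}
\end{theorem}

The proof applies to rank statistics in any fixed dimension, with ties allowed, such as those of~\cite{WDM}. In a uniformly random permutation, every nonconstant linear function of the 4-profile has standard deviation $\Omega(n^{5/2})$~\cite{Eve}. Taking $\varepsilon=n^{-3/2}/\log n$ gives the following.

\begin{corollary}\label{noise}
The 4-profile of any given permutation can be estimated in time $\tilde O(n)$, so that for every fixed nonconstant linear function of it, the error is negligible relative to that function's standard deviation under independence.
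\end{corollary}

We end with open questions in Section~\ref{discuss}.

\begin{remark*}
The notation $\tilde O$ hides polylogarithmic factors, and the machine is a word RAM with words of logarithmic length. The exponent $\omega$ is taken over $\mathbb{Q}$. We use two standard consequences of $\omega=2$, for every fixed $\eta>0$. First, $s\times s$ matrices have a bilinear algorithm with $O(s^{2+\eta})$ multiplications. It is a power of one fixed algorithm, so its coefficients have $O(\log s)$ bits over a common denominator. Second, by cutting into squares, any rectangular product takes $O(S^{1+\eta})$ operations, where $S$ is the total number of entries in the two factors and the result.
\end{remark*}

\section{Products}\label{products}

The goal of this section is the following data structure. Its dimensions are those that will arise for 4-cycles, with $q$ close to $m^{1/5}$.

\begin{proposition}\label{ds}
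Suppose that $\omega=2$. There is $0<\delta\le\frac1{50}$ such that the following holds for every $\eta>0$. Let $X$ be a $q^3\times D$ matrix and $Y$ a $D\times q^4$ matrix, with $D\le q^3$ and integer entries of $O(\log q)$ bits. After deterministic preprocessing in time
$$ O\!\left(q^{\eta}\left(q^{7-\delta}+Dq^4\right)\right), $$
any entry of $XY$ can be computed in time $O(q^{1/5})$.
\end{proposition}

The product has $q^7$ entries, and $Dq^4$ is the size of $Y$. It is essential that $\delta$ does not depend on how close $D$ is to $q^3$.

A recursive multiplication algorithm reduces one product to many smaller ones, and a single entry of the result may depend on all of them. We modify the recursion so that a query descends into very few of the smaller products. The rest of its answer is read from a table.

\bigskip \noindent \textbf{Rows from Columns} \medskip

The tool is a fact about square arrays: given a short linear summary of the array, each row can be recovered from a few columns. The proof uses interpolation on the middle of a binomial distribution, as in the work of Alman and Williams on matrix rigidity~\cite{AW}.

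Let $R=2^\kappa$, and consider arrays $Z(r,j)$ indexed by $r,j\in\{0,1\}^\kappa$.

\begin{lemma}\label{rows}
For every $\varepsilon>0$ there is $0<\tau(\varepsilon)\le1$ such that, for all large $\kappa$, the identity map on $R\times R$ rational arrays can be written as
$$ Z\;=\;UVZ\;+\;GZ $$
with linear maps $U,V,G$ that have the following properties.
\begin{itemize}
\item[(a)] The vector $VZ$ has at most $R^{2-\tau}$ entries.
\item[(b)] Row $r$ of $GZ$ depends only on the columns of $Z$ in a Hamming ball $B(r)$ centered at $r$. These balls have a common radius and a size $b\le R^{\varepsilon}$.
\end{itemize}
The maps are explicit, with coefficients of $\kappa^{O(1)}$ bits over a common denominator.
\end{lemma}

\begin{proof}
Let $S_i$ act on arrays by exchanging the $i$th bit of the row index with the $i$th bit of the column index. These involutions commute, and their product $T=S_1\cdots S_\kappa$ is transposition. Put $W=\sum_i(I-S_i)/2$.

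The space of arrays is the $\kappa$th tensor power of the space of $2\times2$ arrays. The latter has a basis of three symmetric arrays $e_{00}$, $e_{11}$, $e_{01}+e_{10}$ and one antisymmetric array $e_{01}-e_{10}$. A tensor product of these with $w$ antisymmetric factors is an eigenvector of $W$ with eigenvalue $w$, and of $T$ with eigenvalue $(-1)^w$. For a uniformly random one of the $R^2$ basis vectors, $w$ is binomial with parameters $\kappa$ and $1/4$.

Choose $0<\beta<\frac14$ such that the binary entropy of $2\beta$ is at most $\varepsilon$. Let $f$ be the polynomial of least degree with $f(w)=(-1)^w$ at all integers $w$ such that $|w-\kappa/4|\le\beta\kappa$. Its degree is at most $2\beta\kappa$. Define $G=Tf(W)$.

The map $I-G$ is diagonal in our basis, and vanishes on the basis vectors with $|w-\kappa/4|\le\beta\kappa$. By Hoeffding's inequality, at most $2e^{-2\beta^2\kappa}R^2\le R^{2-\beta^2}$ basis vectors remain. Let $V$ return the coordinates of $Z$ along those, and let $U$ complete the factorization $I-G=UV$. This gives (a) with $\tau=\beta^2$.

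The map $f(W)$ is a linear combination of products $S_J=\prod_{i\in J}S_i$ with $|J|\le2\beta\kappa$. The entry $(TS_JZ)(r,j)=(S_JZ)(j,r)$ is an entry of $Z$ whose column index agrees with $r$ outside $J$. This gives (b) with radius $2\beta\kappa$. The bound on the coefficients follows from Lagrange's formula.
\end{proof}

Since the lemma is a linear identity, it also holds for arrays whose entries are vectors.

\bigskip \noindent \textbf{One Step} \medskip

Fix a bilinear algorithm for $s\times s$ matrices with $R=2^\kappa\ge s^2$ multiplications, adding zero terms if needed. It consists of linear forms $\alpha_j,\beta_j$ and coefficients $c_{oj}$ such that
$$ (AA')_o\;=\;\sum_{j\in\{0,1\}^\kappa}c_{oj}\,\alpha_j(A)\,\beta_j(A') \qquad\quad o\in\{1,\dots,s\}^2 . $$
This identity remains valid for block matrices.

Let $X$ be an $a\times D$ matrix and $Y$ a $D\times N$ matrix, where $sR$ divides $a$, and $s$ divides $D$ and $N$. Cut $Y$ into an $s\times s$ grid of blocks, and let $Y_j=\beta_j(Y)$. This is a $\frac Ds\times\frac Ns$ matrix.

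Divide the rows of $X$ into \emph{bands} of $s$ rows, and group the bands into \emph{bundles} of $R$ bands. Consider one bundle, with bands $X_r$ for $r\in\{0,1\}^\kappa$. We view $X_r$ as an $s\times s$ matrix whose entries are row vectors of length $D/s$, and set
$$ x_{rj}\;=\;\alpha_j(X_r), \qquad\quad Z(r,j)\;=\;x_{rj}\,Y_j . $$
The array $Z$ is never computed. The product $X_rY$ consists of $s^2$ row vectors of length $N/s$, and each is a linear combination of the entries in row $r$ of $Z$. Lemma~\ref{rows} turns this into
\begin{equation}\label{step}
(X_rY)_o\;=\;\sum_j c_{oj}\,(UVZ)(r,j)\;+\sum_{j\in B(r)}x'_{orj}\,Y_j ,
\end{equation}
where, writing $G(r,j';r',j)$ for the coefficient of $Z(r',j)$ in $(GZ)(r,j')$,
$$ x'_{orj}\;=\;\sum_{r',\,j'}c_{oj'}\;G(r,j';r',j)\;x_{r'j} . $$
The point is that all entries in column $j$ of $Z$ have the same right factor $Y_j$, so any combination of them is a single product with $Y_j$.

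We prepare one object for each sum in~\eqref{step}.

\begin{definition*}
The \emph{table} of the pair $(X,Y)$ consists of the vectors $VZ$ of all the bundles. The \emph{children} of $(X,Y)$ are the $R$ pairs $(X'_j,Y_j)$, where the rows of $X'_j$ are the vectors $x'_{orj}$, over all bundles, all $o$, and all $r\in B(j)$.
\end{definition*}

A child has $\frac{a}{sR}\cdot s^2b\le\frac{ab}{s}$ rows, and we add zero rows to make it exactly $ab/s$.

Each entry of $VZ$ has the form $\sum_j\big(\sum_r v_{rj}x_{rj}\big)Y_j$ with scalars $v_{rj}$. Therefore the whole table is one matrix product $\widehat X\,\widehat Y$, where $\widehat Y$ stacks all the $Y_j$ on top of each other. Its three dimensions are at most
\begin{equation}\label{dims}
\frac{aR^{1-\tau}}{s}\;,\qquad\frac{RD}{s}\;,\qquad\frac{N}{s}\;.
\end{equation}
By~\eqref{step}, an entry of $XY$ is a known linear combination of at most $R^2$ table entries, plus one entry from the product of each of $b$ children.

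\bigskip \noindent \textbf{Proof of Proposition~\ref{ds}} \medskip

Increasing $q$ by a constant factor, assume that $q=s^{50}$ where $s$ is a large power of two. We repeat the above step for $M=146$ levels. Pad $D$ to a multiple of $s^{M}$. This keeps $D\le q^3$ and adds at most $q^{7-4/50}$ to $Dq^4$.

Each level multiplies the number of rows by its ball size, and the tables of later levels must make up for that. We therefore use a different ball at every level, and choose the parameters backwards:
$$ \varepsilon_{M-1}=\frac1M,\qquad \tau_i=\tau(\varepsilon_i),\qquad \varepsilon_{i-1}=\min\Big(\varepsilon_i,\frac{\tau_i}{2M}\Big). $$
Let $b_i\le R^{\varepsilon_i}$ be the ball size at level $i$, and let $\Lambda_i=b_0\cdots b_{i-1}$. Then
\begin{equation}\label{growth}
\Lambda_i\le R^{\tau_i/2}\quad\text{for } i<M,\qquad\quad\Lambda_M\le R .
\end{equation}
Set $\delta=\frac1{50}\min_i\tau_i$, so that $R^{-\tau_i/2}\le q^{-\delta}$ for all $i$. This is an absolute constant. Only now do we choose the bilinear algorithm. Writing $\lambda=R/s^2$, the assumption $\omega=2$ lets us require $R\le s^3$ and $\lambda^M\le q^{\eta/3}$.

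Level $0$ is the pair $(X,Y)$, and level $i+1$ consists of the children of the pairs at level $i$. Thus level $i$ has $R^i$ pairs, with dimensions
$$ \Lambda_i\,q^3/s^i,\qquad D/s^i,\qquad q^4/s^i . $$
For $i<M$ the divisibility conditions hold, since $q^3/s^i\ge s^5$ and $sR\le s^4$ are powers of two. We compute the tables and the children of all pairs at levels $i<M$. By~\eqref{dims} and~\eqref{growth}, the total numbers of entries over one level are bounded as follows.
\begin{align*}
\text{tables:}&\qquad \lambda^{i+1}\Lambda_iR^{-\tau_i}\,q^7\;\le\;\lambda^Mq^{7-\delta}\\
\text{matrices } \widehat Y:&\qquad \lambda^{i+1}Dq^4\;\le\;\lambda^MDq^4\\
\text{matrices } \widehat X:&\qquad \lambda^{i+1}\Lambda_iR^{1-\tau_i}\,q^3D\;\le\;\lambda^MR\,q^6\\
\text{matrices } X'_j:&\qquad \lambda^{i+1}\Lambda_{i+1}\,q^3D\;\le\;\lambda^MR\,q^6
\end{align*}

Each entry of $\widehat X$ or $X'_j$ is a fixed combination of at most $s^2R$ entries of the current left factor. The coefficients of these combinations, and those in~\eqref{step}, are prepared once per level in $O(R^{10})\le O(q)$ operations. Computing all these entries directly takes $O(\lambda^Ms^2R^2q^6)\le O(\lambda^Mq^{6.16})$ operations.

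The matrices $Y_j$ of a pair are obtained by multiplying the $R\times s^2$ coefficient matrix of the forms $\beta_j$ by the right factor, rearranged with one block in each row. We perform this product, and the product $\widehat X\,\widehat Y$, by fast matrix multiplication. Since $\omega=2$, the cost is within a factor $O(q^{\eta/3})$ of the sizes listed above. There are constantly many levels, so all numbers have polylogarithmic length. This proves the bound on preprocessing.

Queries are answered by Algorithm~\ref{query}, which is correct by~\eqref{step}.

\begin{algorithm}[h]
\caption{Return one entry of $XY$}
\label{query}
\begin{algorithmic}[1]
\Function{entry}{pair $(X,Y)$ at level $i$, row, column}
\If{$i=M$}
\State \Return the inner product of the row and the column
\Comment{length $\le s^4$}
\EndIf
\State locate the entry as coordinate $z$ of $(X_rY)_o$ in its bundle
\State $t\leftarrow$ coordinate $z$ of $\sum_jc_{oj}(UVZ)(r,j)$
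\Comment{$\le R^2$ table entries}
\For{$j$ \textbf{in} $B(r)$}
\State $t\leftarrow t+\textsc{entry}\big((X'_j,Y_j),\,x'_{orj},\,z\big)$
\EndFor
\State \Return $t$
\EndFunction
\end{algorithmic}
\end{algorithm}

There are $\Lambda_i\le R$ calls at level $i$, each making $O(R^2)$ operations. A query therefore takes $\tilde O(R^3)\le\tilde O(q^{0.18})$ time, and Proposition~\ref{ds} follows.\qed

\section{Cycles}\label{cycles}

We first turn the data structure into an algorithm for intersecting many pairs of sets, and then show that this is the only case of 4-cycle counting that needs a new idea.

\bigskip \noindent \textbf{Set Intersections} \medskip

\begin{lemma}\label{sets}
If $\omega=2$, then there is $0<\delta'<1$ with the following property. Suppose we are given at most $q^3$ sets $S$ of size at most $q^2$, at most $q^4$ sets $T$ of size at most $q$, and a list of at most $q^6$ pairs $(S,T)$. Then the sizes $|S\cap T|$ of all listed pairs can be computed deterministically in time $O(q^{7-\delta'})$.
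\end{lemma}

The direct method takes about $q^7$ time. To improve on it, we split the elements into $K$ parts. Within one part, the product $|S||T|$ drops by about $K^2$, and a hash table of that reduced size suffices to avoid collisions. This leaves $K$ matrix products, whose right factors are together about $K$ times smaller than $q^7$. The hashing is as in the count-min sketch~\cite{CM}, and the greedy choice of primes follows Chan and Lewenstein~\cite{CL}.

\begin{proof}
Rename the elements as integers between $1$ and $2q^5$. Let $K=\lceil q^{\delta/2}\rceil$, with $\delta$ from Proposition~\ref{ds}.

Cut every set into as few chunks as possible of at most $K$ elements. If the elements are colored at random with $K$ colors, then the number $z$ of elements of a given color in a given chunk satisfies $E[2^z]\le(1+1/K)^K\le e$. By the method of conditional expectations, we find in time $\tilde O(K^3q^5)$ a coloring for which the sum of $2^z$ over all chunks and colors is polynomial in $q$. Then every $z$ is $O(\log q)$.

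We treat each color separately and add the results. After restricting to one color, all pairs satisfy
$$ |S|\,|T|\;\le\;P, \qquad\text{where } P=\tilde O(q^{3-\delta}) . $$

Given a map $h$ from the elements to a set of size $D$, let $X[S,p]$ and $Y[p,T]$ count the elements of $S$ and of $T$ that are mapped to $p$. Then
$$ (XY)[S,T]\;=\;|S\cap T|\;+\;\#\{(y,y')\in S\times T:\ y\ne y',\ h(y)=h(y')\} . $$
Call the pairs $(y,y')$ in the last term \emph{collisions}. There are none if and only if the sum of $(y-y')^2=y^2-2yy'+y'^2$ over all $(y,y')\in S\times T$ with $h(y)=h(y')$ is zero. This sum is obtained from three more products of the same shape, with weighted elements. Hence we can recognize the pairs $(S,T)$ whose answer is exact.

It remains to find a good $h$. Let $L=2^{\lceil\sqrt{\log q}\rceil}$. A nonzero difference of two elements is divisible by at most an $O((\log q)/L)$ fraction of the primes in $[L,2L]$. Start with a constant map $h$, and repeatedly replace $h(y)$ by $(h(y),\,y\bmod p)$ for one of these primes. In each step, try all of them, and keep one that minimizes the sum of $(XY)[S,T]$ over the list. This prime also minimizes the total number of collisions, which is therefore multiplied by $O((\log q)/L)$. Meanwhile, $D$ grows by a factor of at most $2L$.

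Initially there are at most $P$ collisions per pair. After a predetermined number $O(\sqrt{\log q})$ of steps, their average is at most $1/2$, and
$$ D\;\le\; P\cdot L\cdot(\log q)^{O(\sqrt{\log q})}\;=\;q^{3-\delta+o(1)} . $$
At least half of the listed pairs now have no collision. We record their answers, remove them from the list, and start again. The list is empty after $O(\log q)$ rounds.

Over all colors, we build the data structure $Kq^{o(1)}$ times and make at most $q^6$ queries each time. With $\eta=\delta/8$, the total time is
$$ Kq^{o(1)}\left(q^{7-\delta+\eta}+q^{6+1/5}\right)\;=\;O(q^{7-\delta/4}) . \qedhere $$
\end{proof}

\bigskip \noindent \textbf{Proof of Theorem~\ref{main}} \medskip

A simple graph with $m$ edges and $C$ cycles of length four has $8C+2\sum_v\deg(v)^2-2m$ closed walks of length four. It is thus enough to count these walks.

Let $\gamma=\delta'/75$. Discard isolated vertices, and divide the others into five classes by the degree thresholds
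$$ m^{1/5-3\gamma},\qquad m^{1/5+2\gamma},\qquad m^{2/5-\gamma},\qquad m^{2/5+4\gamma} . $$
A class is \emph{low} if its degrees are at most $m^{1/5+2\gamma}$, and \emph{high} if they exceed $m^{2/5-\gamma}$. A class with degrees above $\Delta$ has at most $2m/\Delta$ vertices.

For each choice of classes $V_1,V_2,V_3,V_4$, not necessarily distinct, we count the closed walks $v_1v_2v_3v_4$ with $v_i\in V_i$. Let $P_i$ be the matrix that counts two-step walks from $V_{i-1}$ through $V_i$ to $V_{i+1}$, with indices modulo $4$. The desired number is
$$ \operatorname{tr}(P_1P_3)\;=\;\operatorname{tr}(P_2P_4) . $$
If $V_i$ is not high, then $P_i$ is found in time $\tilde O(m^{7/5-\gamma})$ by listing these walks. We go over five cases, assuming in each one that the earlier ones do not apply. The first four follow~\cite{YZ}, with slightly shifted thresholds.

\begin{itemize}
\setlength\itemsep{0.4em}
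\item[(a)] \emph{Two opposite classes are not high.} List the walks through both.

From now on two consecutive classes are high, say $V_1$ and $V_2$. Each has at most $2m^{3/5+\gamma}$ vertices.

\item[(b)] \emph{One of $V_3,V_4$ is not low,} say $V_3$. Then $|V_3|\le2m^{4/5-2\gamma}$, and dense multiplication gives $P_2$ in time $m^{7/5-\gamma+o(1)}$. We find $P_4$ in the same way if $V_4$ is high, and by listing otherwise.

\item[(c)] \emph{One of $V_3,V_4$ has degrees at most $m^{1/5-3\gamma}$.} Every edge $v_3v_4$ extends to at most $m^{2/5-\gamma}$ walks $v_2v_3v_4v_1$. List them, and test whether $v_1v_2$ is an edge.

From now on $|V_3|,|V_4|\le2m^{4/5+3\gamma}$.

\item[(d)] \emph{Both $V_1$ and $V_2$ have degrees above $m^{2/5+4\gamma}$.} They have at most $2m^{3/5-4\gamma}$ vertices, so dense multiplication again gives $P_2$ in time $m^{7/5-\gamma+o(1)}$. We find $P_4$ by listing.

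\item[(e)] \emph{One of $V_1,V_2$ has degrees at most $m^{2/5+4\gamma}$,} say $V_1$. Put $q=\lceil2m^{1/5+2\gamma}\rceil$. Listing gives $P_4$, which has at most $2m^{6/5+2\gamma}\le q^6$ nonzero entries since $V_4$ is low. We need only the corresponding entries of $P_2$. Each is the size of the intersection of the neighborhoods in $V_2$ of some $v_1\in V_1$ and $v_3\in V_3$. There are at most $q^3$ neighborhoods of the first kind, of size at most $q^2$, and at most $q^4$ of the second kind, of size at most $q$. By Lemma~\ref{sets}, the time is
$$ O(q^{7-\delta'})\;\le\;O(m^{7/5+14\gamma-\delta'/5})\;=\;O(m^{7/5-\gamma}) . $$
\end{itemize}
The total running time is $O(m^{7/5-\gamma/2})$, which proves Theorem~\ref{main}.\qed

\begin{remark*}
All our savings were fixed before the matrix multiplication algorithm was chosen. Hence there is an absolute $\eta_0>0$ such that Theorem~\ref{main} holds under the weaker assumption $\omega<2+\eta_0$.
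\end{remark*}

\bigskip \noindent \textbf{Proof of Corollary~\ref{all}} \medskip

By the equivalences of~\cite{DG19,DG20} quoted in the introduction, it suffices to count 4-cycles. By Theorem~\ref{main}, we may assume that $\omega>2$. We include the standard argument for this case.

Let $\omega(t)$ be the exponent of matrix multiplication with dimensions $n,n,n^t$, in any order. The function $\omega(t)-t$ is convex, and tends to $1$ as $t\to\infty$~\cite{LR}. Its value at $t=1$ is $\omega-1>1$. It follows that
\begin{equation}\label{rect}
\omega(t)\;<\;\omega+t-1\qquad\text{for all } t>1 .
\end{equation}

For $0<x<\frac12$, call a degree low if it is at most $m^x$, and high if it exceeds $m^{2x}$. Use cases (a) and (b) above, and list walks as in (c) when $V_3$ and $V_4$ are both low. The resulting exponent is
$$ \max\Big(1+2x,\;\;(1-2x)\,\omega\big(\tfrac{1-x}{1-2x}\big)\Big) . $$
At $x=\frac{\omega-1}{2\omega+1}$ the first term equals $\frac{4\omega-1}{2\omega+1}$, and the second is strictly smaller by~\eqref{rect}. A slightly smaller $x$ brings both terms below this value.\qed

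\section{Estimates}\label{estimates}

This section is independent of the previous two. We work with $n$ points in $\mathbb{R}^d$, where ties are allowed, and each coordinate is given as a rank written with $L=\lceil\log_2n\rceil$ bits. Let $h$ be a fixed function of $k$ points, with rational values in $[0,1]$, that depends only on their relative order in each coordinate. We estimate its average $\bar h$ over all $n^k$ tuples of points. Both $k$ and $d$ are constants.

\begin{example*}
Take the points $(i,\pi(i))$, and let $h$ indicate that the $k$ points go strictly from left to right and form the pattern $\sigma$. Then $\bar h=\#\sigma(\pi)/n^k$.
\end{example*}

In general, one can exclude tuples with repeated points by adding the index of each point as an extra coordinate.

\bigskip \noindent \textbf{Boxes} \medskip

\begin{definition*}
A \emph{cell} is a $d$-tuple of binary words of length at most $L$. It contains the points whose coordinates start with these words, and its \emph{mass} is the fraction of such points. A \emph{box} $Q$ is a $k$-tuple of cells, and its mass $\mu(Q)$ is the product of their masses. A box is \emph{open} if, in some coordinate, two of its cells have the same word and its length is less than $L$.
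\end{definition*}

To \emph{split} an open box, take the first such coordinate and word, and append one bit to this word in every cell that has it, in all possible ways. This partitions the box into at most $2^k$ boxes. Starting from the box of empty words, and splitting as long as possible, we get a tree $\mathcal T$ of boxes.

Two properties hold throughout $\mathcal T$, by induction. First, two words in the same coordinate are either equal, or neither is a prefix of the other. So $h$ is constant on a box that is not open. Second, if the last bit of a nonempty word is removed, then what remains is a proper prefix of the word of another cell in that coordinate.

\begin{lemma}\label{sqrt}
For every set of points, $\;\sum_{Q\in\mathcal T}\sqrt{\mu(Q)}\,\le\,H$, where $H=L^{O(1)}$.
\end{lemma}

\begin{proof}
The \emph{shape} of a box records the length and the last bit of each word, and the length of the longest common prefix of every two words in the same coordinate. There are $L^{O(1)}$ shapes. We show that each contributes at most $1$.

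Fix a shape that occurs in $\mathcal T$. Regard all bits other than last bits as variables, and identify corresponding bits in a common prefix. By the second property above, each variable appears in at least two cells. For an assignment $\xi$, let $f_i(\xi)$ be the mass of the $i$th cell. Different values of that cell's own variables give disjoint cells, so the sum of $f_i$ over these variables is at most $1$.

We bound $\sum_\xi\prod_i\sqrt{f_i(\xi)}$ by summing over one variable $z$ at a time. If $z$ appears in the set of cells $J$, then $|J|\ge2$, and
$$ \sum_z\,\prod_{i\in J}\sqrt{f_i}\;\le\;\prod_{i\in J}\Big(\sum_zf_i\Big)^{1/2} . $$
Here we apply Cauchy--Schwarz to two factors, and bound each other $f_i$ by its sum over $z$. After all variables are eliminated, every factor is at most $1$.
\end{proof}

The last step is a case of the generalized H\"older inequality for hypergraphs, see~\cite{Fri}.

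\bigskip \noindent \textbf{Proof of Theorem~\ref{approx}} \medskip

Given a threshold $\theta>0$, start from the root and split only open boxes of mass at least $\theta$. By Lemma~\ref{sqrt}, there are at most $H/\sqrt\theta$ splits. The resulting leaves partition the $n^k$ tuples, and the open ones satisfy
$$ \sum\mu(Q)\;\le\;H\theta^{1/2},\qquad\quad\sum\mu(Q)^2\;\le\;H\theta^{3/2} . $$
From every nonempty leaf $Q$ pick one tuple, evaluate $h$ on it, and multiply by $\mu(Q)$. Return the sum. Only open leaves contribute to the error.

For (a), pick the tuples arbitrarily and take $\theta=(\varepsilon/H)^2$. The error is at most $\varepsilon$, and there are $\tilde O(\varepsilon^{-1})$ boxes. For (b), pick them uniformly and independently, as in stratified sampling, and take $\theta=(\varepsilon^2/H)^{2/3}$. The estimate is unbiased with variance at most $\varepsilon^2$, and there are $\tilde O(\varepsilon^{-2/3})$ boxes.

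It remains to count and to sample the points in a cell. Choose a step $\ell$, and call a length \emph{round} if it equals $L$ or is a multiple of $\ell$. For every $d$-tuple of round lengths, radix sort the points by their prefixes of these lengths, in time $O(n)$. Any cell is a disjoint union of at most $2^{\ell d}$ cells of round lengths, and each of those is an interval in a sorted list, found by binary search. With $\ell=1$ we obtain the two stated $\tilde O$ bounds.

If $\varepsilon\ge n^{-3/2+c}$, take $\ell=\lceil cL/2d\rceil$. Then there are constantly many lists, and the work on boxes in (b) is $\tilde O(n^{1-2c/3}\cdot n^{c/2})=o(n)$. The total time is $O(n)$.\qed

\begin{remark*}
A test only compares $\bar h$ with a critical value $t$. If $\bar h\ne t$, then running (a) with $\varepsilon=\frac12,\frac14,\dots$ decides this comparison \emph{exactly} in time $\tilde O(n+1/|\bar h-t|)$. For a statistic that fluctuates on the scale $1/n$, this is nearly linear unless it lands unusually close to $t$.
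\end{remark*}

\section{Discussion}\label{discuss}

Write $d(4)$ for the best exponent of the 4-profile, as in~\cite{EL}. Our results leave the following questions.

\begin{enumerate}
\setlength\itemsep{0.5em}
\item
Does $\omega=2$ imply $d(4)\le4/3$? Our saving is tiny because each of the 146 levels roughly squares it. Sharing tables between levels, or strengthening Lemma~\ref{rows}, would be a first step.
\item
Is there a version of Proposition~\ref{ds} that beats rectangular matrix multiplication when $\omega$ is well above $2$? Our tables have fewer entries than the original product, but a longer inner dimension, and we use $\omega=2$ to make this exchange profitable.
\item
How small an error can be reached in nearly linear time? Theorem~\ref{approx} gives $n^{k-3/2}$ for every $k$. On the other hand, inflating each entry of a permutation into an increasing run of length $b$ multiplies $\#\textit{2413}$ by exactly $b^4$. So an error of $n^{4-c}$ for 4-patterns, with $0<c\le4$, would give an exact algorithm with exponent $4/c$.
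\end{enumerate}

Both algorithms are of a theoretical nature. For the second one, the obstacle to practical use is the power of $\log n$ in Lemma~\ref{sqrt}, and it would be useful to know how many boxes are needed on typical data.

\end{document}
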